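\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Int}{Int}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title[]{A connected sum can lower the LS-category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The formula $\cat(M\# N)=\max\{\cat M,\cat N\}$ for closed orientable
manifolds, published by Dranishnikov and Sadykov, is false. We construct
smooth closed simply connected $24$-manifolds with $\cat M=4$ and
$\cat(M\# N)=3$. They also disprove Rudyak's conjecture on maps of degree
one. We give a short proof of the corrected statement: $\cat(M\# N)$ is
either $\max\{\cat M,\cat N\}$ or one less.
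\end{abstract}

\maketitle

\section{Introduction}

A space $X$ has \emph{Lusternik-Schnirelmann category} $\cat X\le k$ if it
is a union of $k+1$ open sets whose inclusions into $X$ are null-homotopic.
A smooth function on a closed manifold $M$ has more than $\cat M$ critical
points~\cite{CLOT}, and so one would like to compute the category of a
manifold from its pieces.

For connected sums the expected answer is the one that holds for wedges:
\begin{equation}\label{eq:sum}
\cat(M_1\# M_2)=\max\{\cat M_1,\cat M_2\}.
\end{equation}
The inequality $\le$ was obtained by Newton~\cite{Ne} for summands of
category at least $3$, and by Dranishnikov~\cite{Dr1} in general. The
equality for closed connected orientable manifolds is the main theorem of
Dranishnikov and Sadykov~\cite{DS1}. In~\cite{DS2} they gave a second
argument, intended to cover all closed manifolds.

This note began as an attempt to simplify the proof of~\eqref{eq:sum}. We do
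not give such a proof, because \emph{the formula is false}, even for simply
connected manifolds.

\begin{theorem}\label{th:1}
There are smooth closed simply connected $24$-manifolds $M$ and $N$ such
that, for any choice of orientations,
\[
\cat M=4,\qquad \cat N=2,\qquad \cat(M\# N)=3.
\]
\end{theorem}

According to Rudyak's conjecture~\cite{Ru1,Ru2}, the domain of a degree one
map of closed oriented manifolds has category at least that of the target.
This is known in low dimensions~\cite{Ru2,DK}, and under assumptions on the
dimension and the normal bundles~\cite{Ru1,DSc}. A candidate counterexample
of a different kind was proposed in~\cite{Dr2}. The collapsing map
$M\# N\to M$ has degree one, so we obtain the following.

\begin{corollary}
Rudyak's conjecture is false.
\end{corollary}

Here is what remains of~\eqref{eq:sum} in general. The lower bound is
attained in Theorem~\ref{th:1}, and the upper bound is attained when $M_2$
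is a sphere.

\begin{theorem}\label{th:2}
Let $M_1$ and $M_2$ be closed connected $n$-manifolds, orientable or not,
and let $k=\max\{\cat M_1,\cat M_2\}$. Then
\[
k-1\le\cat(M_1\# M_2)\le k.
\]
\end{theorem}

The manifold $M$ is $P\times S^2$, where $P$ is an $S^2$-bundle over
$S^{20}$ with clutching class $\beta\in\pi_{19}(S^3)$. Iwase~\cite{Iw1,Iw2}
used bundles of this kind as counterexamples to Ganea's conjecture, and
computed their category by means of the Berstein-Hilton
invariant~\cite{BH}. What we need to know about $M$ is essentially due to
him, although we prove it directly. The obstruction to $\cat M\le3$ lies on
the top cell and is given by the fourfold suspension $E^4\beta$. The new
point is that the other summand can cancel this obstruction. We choose
$\beta$ so that $E^4\beta=y\circ\nu$, where $y$ dies under suspension, and
we choose a sphere bundle $N$ in which $\nu$ occurs in the attaching map of
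the top cell. Besides standard homotopy theory, the proof uses only a few
relations from Toda's book~\cite{To}, which are listed in the proof of
Proposition~\ref{p:toda}.

\subsubsection*{Organization of the paper}
Section~\ref{s:join} fixes a model of the Ganea fibrations, and
section~\ref{s:prelim} collects auxiliary statements. Theorems~\ref{th:1}
and~\ref{th:2} occupy sections~\ref{s:1} and~\ref{s:2}. Two small examples
in section~\ref{s:ex} isolate the steps that fail in~\cite{DS1}
and~\cite{DS2}.

\section{Fiberwise join product}\label{s:join}

Let $Z$ be a connected pointed CW complex or manifold. The $k$-th
\emph{Ganea fibration} $p\colon G^kZ\to Z$ is the fiberwise join of $k+1$
copies of the path fibration. Thus a point of $G^kZ$ over $z$ is a formal
convex combination $t_0\gamma_0+\dots+t_k\gamma_k$ of paths from the base
point to $z$, where $\gamma_i$ is ignored if $t_i=0$. The fiber is the join
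$*^{k+1}\Omega Z$. A pointed map $f\colon Z\to Z'$ induces a map
$f_G\colon G^kZ\to G^kZ'$ over $f$.

A \emph{lift} of $f\colon W\to Z$ is a map $\ell\colon W\to G^kZ$ with
$p\ell=f$. By Schwarz's theorem~\cite{Sch,CLOT}, $p$ has a section if and
only if $\cat Z\le k$, and $f$ has a lift whenever $\cat W\le k$. A homotopy
through lifts of $f$ is called \emph{vertical}. Since $p$ is a fibration, a
vertical homotopy of a lift over a subcomplex of $W$ extends over $W$.

Write $SA$ for the unreduced suspension of a finite pointed complex $A$. Its
points $[a,h]$ have a \emph{height} $h\in[0,1]$, and its base point is the
south pole $h=0$. Throughout the paper
\[
Q=S^2\times S^2=SS^1\times SS^1.
\]
The usual proof of the product inequality for the category gives natural
sections, as follows.

\begin{proposition}\label{p:tau}
There are sections $\tau_A\colon SA\times Q\to G^3(SA\times Q)$ such that
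$\tau_{A'}\circ(Sf\times1)=(Sf\times 1)_G\circ\tau_A$ for every pointed map
$f\colon A\to A'$.
\end{proposition}

\begin{proof}
For a point of a suspension of height $<1$, let $\gamma^-$ be the path that
reaches it from the south pole along its meridian. For a point of height
$>0$, let $\gamma^+$ be the path that goes up the base meridian to the north
pole, and then down the meridian of the point.

Given $z\in SA\times SS^1\times SS^1$, list the heights of its three
coordinates as $h_1\ge h_2\ge h_3$, and put $h_0=1$, $h_4=0$. On the open
set where $h_j>h_{j+1}$, the set of the $j$ highest coordinates is well
defined and locally constant. These coordinates have height $>0$, and the
others have height $<1$. Let $\gamma_j(z)$ be the path given by $\gamma^+$
in the former coordinates and by $\gamma^-$ in the latter. Then
$\tau_A(z)=\sum_{j=0}^3(h_j-h_{j+1})\gamma_j(z)$ is a section. It is natural
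because $Sf$ preserves heights, meridians and the base meridian.
\end{proof}

\section{Preliminary results}\label{s:prelim}

Let $M_1$ and $M_2$ be closed connected $n$-manifolds, $n\ge2$, and let
$Y=M_1\cup_DM_2$ be their union along a locally flat closed $n$-ball $D$.
Then
\[
Y\simeq M_1\vee M_2,\qquad X:=Y\setminus\Int D=M_1\# M_2.
\]
We take the base point in $X$. The next statement is the known argument for
the upper bound~\cite{Ne,DS1}, and we include its proof.

\begin{proposition}\label{p:down}
If $k\ge2$ and $G^kY\to Y$ has a section over $X$, then $\cat X\le k$.
\end{proposition}

\begin{proof}
Since $Y$ is $X$ with an $n$-cell attached, the map $\Omega X\to\Omega Y$ is
$(n-2)$-connected. Joining a map with the identity of a nonempty space $C$
raises its connectivity by at least one, because
$A*C\simeq\Sigma(A\wedge C)$. Changing one factor at a time, we see that
$*^{k+1}\Omega X\to *^{k+1}\Omega Y$ is $(n-2+k)$-connected. Hence the map
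$G^kX\to(G^kY)|_X$ of fibrations over $X$ is $n$-connected. As $X$ has the
homotopy type of an $n$-dimensional complex, the given section factors
through $G^kX$ up to homotopy. So $G^kX\to X$ has a homotopy section, and
therefore a section.
\end{proof}

\begin{proposition}\label{p:glue}
Let $Y$ be simply connected and $k\ge2$. Suppose that $G^kY\to Y$ has
sections over $M_1\setminus\Int D$ and over $M_2\setminus\Int D$ whose
restrictions to $\partial D$ represent the same element of
$\pi_{n-1}(G^kY)$. Then $\cat X\le k$.
\end{proposition}

\begin{proof}
The fiber $F$ and the total space are simply connected, so base points play
no role. Every map $S^n\to Y$ has a lift, since $\cat S^n=1$. By the exact
sequence of the fibration, $\pi_{n-1}(F)\to\pi_{n-1}(G^kY)$ is injective.
The fibration is fiber homotopy trivial over $D$, so a section over
$\partial D$ is determined up to vertical homotopy by its class in
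$\pi_{n-1}(p^{-1}D)\cong\pi_{n-1}(F)$. Thus the two sections are vertically
homotopic over $\partial D$. After deforming one of them we can glue them to
a section over $X$, and Proposition~\ref{p:down} applies.
\end{proof}

Let $\Delta_k\colon Z\to Z^{\wedge k}$ be the reduced diagonal
$z\mapsto z\wedge\dots\wedge z$. It is null-homotopic if $\cat Z<k$, since
then the diagonal $Z\to Z^k$ deforms into the fat wedge~\cite{CLOT}. The
following is a special case of the classical relation between $\Delta_2$ and
Hopf invariants~\cite{BS}. We write $E$ for the suspension homomorphism.

\begin{proposition}\label{p:diag}
Let $\eta\colon S^3\to S^2$ be the Hopf map, let $\beta\in\pi_t(S^3)$ be a
suspension, and let $K=S^2\cup_{\eta\beta}e^{t+1}$. Then
$\Delta_2\colon K\to K\wedge K$ is homotopic to the composition
\[
K\xrightarrow{\ c\ }K/S^2=S^{t+1}\xrightarrow{\ \pm E\beta\ }
S^2\wedge S^2\subset K\wedge K.
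\]
\end{proposition}

\begin{proof}
A fixed null-homotopy of $\Delta_2$ on $S^1$ gives a null-homotopy $H_A$ of
$\Delta_2$ on each reduced suspension $\Sigma A=S^1\wedge A$, naturally in
$A$. Let $A$ be a sphere and $f\colon\Sigma A\to S^2=\Sigma S^1$ a pointed
map. Then $\Delta_2f=(f\wedge f)\Delta_2$ has two null-homotopies,
$H_{S^1}f$ and $(f\wedge f)H_A$. Together they define a map
$\delta(f)\colon\Sigma^2A\to S^2\wedge S^2$, and by naturality
$\delta(f\circ\Sigma g)=\delta(f)\circ\Sigma^2g$.

Consider $\Delta_2$ on the mapping cone $S^2\cup_fC\Sigma A$. On $C\Sigma A$
it factors through the contractible space $C\Sigma A\wedge C\Sigma A$. So it
can be deformed, relative to $S^2$, until it equals $(f\wedge f)H_A$ on the
cone. Contracting its restriction to $S^2$ by $H_{S^1}$ then gives
$\Delta_2\simeq(\pm\delta(f))\circ c$.

For $f=\eta$ the mapping cone is $\C P^2$, and its cup square shows that
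$\delta(\eta)$ has degree $\pm1$. Hence
$\delta(\eta\beta)=\delta(\eta)\circ E\beta=\pm E\beta$.
\end{proof}

We use Toda's notation~\cite{To} for the $2$-primary generators $\eta_n$,
$\nu_n$, $\sigma_n$, $\bar\varepsilon_n$ of $\pi_{n+i}(S^n)$, where
$i=1,3,7,15$ respectively. Suspension raises the subscript by one. Put
\begin{align*}
\beta'&=\eta_2\bar\varepsilon_3\in\pi_{18}(S^2),&
\beta&=E\beta'=\eta_3\bar\varepsilon_4\in\pi_{19}(S^3),\\
y'&=\nu_6\sigma_9\nu_{16}\in\pi_{19}(S^6),&
y&=Ey'=\nu_7\sigma_{10}\nu_{17}\in\pi_{20}(S^7).
\end{align*}

\begin{proposition}\label{p:toda}
These classes have the following properties:
\begin{itemize}
\item[(a)] $2E^4\beta=0$ and $E^5\beta\ne0$;
\item[(b)] $E^4\beta=y\circ\nu_{20}$;
\item[(c)] $E^3y=0$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) By \cite[Theorem 12.6]{To}, the $2$-primary part of $\pi_{23}(S^7)$ is
$(\Z/2)^4$, and $\eta_7\bar\varepsilon_8=E^4\beta$ is a member of a basis.
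The homomorphism $E\colon\pi_{23}(S^7)\to\pi_{24}(S^8)$ is injective because
$S^7$ is an H-space.

(b) Suspend twice the relation
$\eta_5\bar\varepsilon_6=\nu_5\sigma_8\nu_{15}\nu_{18}$ of
\cite[Lemma 12.10]{To}.

(c) We have $\nu_{10}\sigma_{13}=2\sigma_{10}\nu_{17}$, see
\cite[(7.19) and Theorem 7.3]{To}, and $2\nu_n\nu_{n+3}=0$ for $n\ge5$, see
\cite[Proposition 5.11]{To}. Therefore
$E^3y=\nu_{10}\sigma_{13}\nu_{20}=\sigma_{10}\circ2\nu_{17}\nu_{20}=0$.
\end{proof}

The relations used in (b) and (c) are also collected in \cite[\S2]{IM}.

\section{Proof of Theorem~\ref{th:1}}\label{s:1}

Identify $SU(2)$ with $S^3=SS^2$ so that the unit is the south pole. This
group acts on $S^2=\C P^1$, and the orbit map of the base point is the Hopf
map. Represent $\beta$ by the map $S\beta'\colon SS^{18}\to SS^2$, and let
$P$ be the $S^2$-bundle over $S^{20}$ with clutching function $\beta$.
Define
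\[
M=P\times S^2.
\]
If $m\colon S^3\times Q\to Q$ denotes the action on the first factor of $Q$,
then
\[
M=Q\cup_g(D^{20}\times Q),\qquad
g=m\circ(\beta\times1)\colon S^{19}\times Q\to Q.
\]
Similarly $P=K\cup e^{22}$, where $K=S^2\cup_{\eta\beta}e^{20}$.

The homomorphism $J\colon\pi_3(SO(20))\to\pi_{23}(S^{20})\cong\Z/24$ is
onto. Choose a vector bundle $\xi$ of rank $20$ over $S^4$ with
$J(\xi)=\nu_{20}$, and define $N$ to be the sphere bundle of $\xi\oplus\R$.
The standard cell structure of a sphere bundle with a section~\cite{JW}
gives
\begin{equation}\label{eq:N}
N=(S^4\vee S^{20})\cup_\varphi e^{24},\qquad
\varphi=\pm[\iota_4,\iota_{20}]\pm\iota_{20}\circ\nu_{20},
\end{equation}
where $\iota_4$ is the section and $\iota_{20}$ is the inclusion of a fiber.
The second term is the attaching map $J(\xi)$ in the Thom space $N/S^4$. The
signs will not matter.

Linear sphere bundles over spheres can be smoothed, so $M$ and $N$ are
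smooth closed simply connected $24$-manifolds. By~\eqref{eq:N} and the
cup-length estimate, $\cat N=2$.

The first lemma is a case of Iwase's results, see \cite[Fact 2.3(3)]{Iw2}.

\begin{lemma}\label{l:four}
$\cat M=4$.
\end{lemma}

\begin{proof}
The complex $P$ has three cells of positive dimension. Hence $\cat P\le3$
and $\cat M\le4$.

We compute $\Delta_3=(\Delta_2\wedge1)\Delta_2$ on $P$. The map $\Delta_2$
is homotopic to a map $d$ into the $22$-skeleton of $P\wedge P$, which is
\[
(K\wedge S^2)\cup(S^2\wedge K)\subset K\wedge K.
\]
On $K\wedge K$ we may replace $\Delta_2\wedge1$ by
$(\pm E\beta\wedge1)(c\wedge1)$, by Proposition~\ref{p:diag}. Since $c$
collapses $S^2$, the map $e=(c\wedge1)d$ takes values in
$S^{20}\wedge S^2$. Thus $\Delta_3$ is homotopic to
\[
P\xrightarrow{\ e\ }S^{22}\xrightarrow{\ \pm E^3\beta\ }S^6
\subset P^{\wedge3}.
\]
The map $e$ pulls a generator of $H^{22}(S^{22})$ back to the product of
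generators of $H^{20}(P)$ and $H^2(P)$. By Poincar\'e duality, $e$ has
degree $\pm1$.

Suppose that $\cat M\le3$. The map $M\to P^{\wedge3}\wedge S^2$ given by
$(u,v)\mapsto u\wedge u\wedge u\wedge v$ factors through
$\Delta_4\colon M\to M^{\wedge4}$, so it is null-homotopic. By the
computation above it is homotopic to
\[
M\xrightarrow{\ e'\ }S^{24}\xrightarrow{\ E^5\beta\ }S^8
\subset P^{\wedge3}\wedge S^2,
\]
where $e'$ has degree $\pm1$. All cells of $P^{\wedge3}\wedge S^2$ outside
$S^8$ have dimension at least $26$, while $\dim(M\times[0,1])=25$. Hence
$E^5\beta\circ e'$ is already null-homotopic in $S^8$.

Since $\dim Q=4$, the map $e'$ factors up to homotopy through a map
$e''\colon M/Q\to S^{24}$, and $[\Sigma Q,S^8]=0$. The Puppe sequence of
$(M,Q)$ now shows that $E^5\beta\circ e''$ is null-homotopic. But
\[
M/Q=S^{20}\wedge Q_+\simeq S^{20}\vee S^{22}\vee S^{22}\vee S^{24},
\]
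and $e''$ has degree $\pm1$ on the last summand. So $E^5\beta=0$, contrary
to Proposition~\ref{p:toda}(a).
\end{proof}

Next we describe the obstruction on the top cell of $M$. For sphere bundles
the corresponding computation is \cite[Lemma 2.6]{Iw2}. We do not need to
identify the class $x$ below, and so a naturality argument is enough.

\begin{lemma}\label{l:M}
There are a ball $D\subset M$, a section $\lambda$ of $G^3M\to M$ over
$M\setminus\Int D$, and a class $x\in\pi_7(G^3M)$ such that
\[
p_*x=0,\qquad[\lambda|_{\partial D}]=x\circ E^4\beta .
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{p:toda}(a), signs can be ignored. Write
$D^{20}=SD^{19}$, and let $\Phi\colon D^{20}\times Q\to M$ be the natural
map, which extends $g$. We regard $G^3Q$ as a subspace of $G^3M$. The maps
\[
\ell=\Phi_G\circ\tau_{D^{19}}\colon D^{20}\times Q\to G^3M,\qquad
u=m_G\circ\tau_{S^2}\colon S^3\times Q\to G^3Q
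\]
are lifts of $\Phi$ and $m$. Proposition~\ref{p:tau}, applied to the
inclusion $S^{18}\subset D^{19}$ and to $\beta'$, gives
\begin{equation}\label{eq:nat}
\ell=u\circ(\beta\times1)\quad\text{on }S^{19}\times Q.
\end{equation}

Since $\cat Q=2$, there is a section $s\colon Q\to G^3Q$, and $sm$ is a
second lift of $m$. Let $B^3\subset S^3$ and $B^{19}\subset S^{19}$ be the
northern hemispheres, let $B^4\subset Q$ be a smooth closed ball, and put
\[
C=B^3\times B^4,\qquad C'=B^{19}\times B^4=(\beta\times1)^{-1}(C).
\]
The fiber of $G^3Q$ is a join of four connected spaces, so it is
$6$-connected. The manifold $(S^3\times Q)\setminus\Int C$ has the homotopy
type of a complex of dimension at most $6$. Hence $u$ and $sm$ are
vertically homotopic over it. Deform $u$ vertically so that $u=sm$ outside
$\Int C$, and deform $\ell$ vertically so that~\eqref{eq:nat} continues to
hold. Now
\begin{equation}\label{eq:agree}
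\ell=sg\quad\text{on }(S^{19}\times Q)\setminus\Int C'.
\end{equation}

Consider the $24$-ball $W=D^{20}\times B^4$. The map $\Phi$ embeds its
interior, and
\[
M_0:=M\setminus\Phi(\Int W)=
Q\cup_g\bigl(D^{20}\times(Q\setminus\Int B^4)\bigr).
\]
By~\eqref{eq:agree}, the maps $s$ and $\ell$ on these two pieces combine to
a section $\lambda$ over $M_0$.

We compare $\lambda\Phi$ and $\ell$ on the sphere $\partial W$. They agree
outside the interior of the $23$-ball $C'\subset\partial W$, and on $C'$
they equal $sm\circ(\beta\times1)$ and $u\circ(\beta\times1)$ respectively.
Therefore their classes in $\pi_{23}(G^3M)$ differ by the composition
\[
S^{23}=C'\cup_\partial C'\longrightarrow C\cup_\partial C=S^7
\xrightarrow{\ x\ }G^3M.
\]
Here the first map is $\beta\times1$ on both halves, and $x$ is $sm$ on one
half and $u$ on the other. The map $px$ factors through the ball $C$, so
$p_*x=0$. The map $\beta\times1\colon C'\to C$ is the cone on
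$\beta'*1\colon S^{18}*S^3\to S^2*S^3$. Its double is the suspension of
$\beta'*1$, that is, $E^5\beta'=E^4\beta$. Finally, $\ell|_{\partial W}$ is
null-homotopic because $\ell$ is defined on $W$. Thus
$[\lambda\Phi|_{\partial W}]=x\circ E^4\beta$.

Let $D$ be the image under $\Phi$ of a smaller concentric ball in $W$. Then
$M\setminus\Int D$ is the mapping cylinder of
$\Phi\colon\partial W\to M_0$, and $\lambda$ extends over it by the homotopy
lifting property. The extension has the required class on $\partial D$.
\end{proof}

Identify $D$ with a ball in the top cell of $N$, with either orientation,
and put $Y=M\cup_DN$. From now on $\lambda$ and $x$ take values in
$G^3Y\supset G^3M$. The key step is to produce the same boundary value from
the side of $N$.

\begin{lemma}\label{l:N}
There is a section $\rho$ of $G^3Y\to Y$ over $N\setminus\Int D$ with
$[\rho|_{\partial D}]=x\circ E^4\beta$.
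\end{lemma}

\begin{proof}
Since $\cat N=2$, the inclusion $N\to Y$ has a lift to $G^3Y$. Let
$a\in\pi_4(G^3Y)$ and $b\in\pi_{20}(G^3Y)$ be its restrictions to the two
spheres in~\eqref{eq:N}. As the lift is defined on the top cell,
\[
\pm[a,b]\pm b\circ\nu_{20}=0,
\]
with the signs of~\eqref{eq:N}.

Define a map $\rho$ from $N\setminus\Int D\simeq S^4\vee S^{20}$ to $G^3Y$
by the classes
\[
a\quad\text{and}\quad b+x\circ y.
\]
Since $p_*x=0$, the map $p\rho$ is homotopic to the inclusion. So we may
deform $\rho$ to a section. The Whitehead product is bilinear, and
composition with the suspension $\nu_{20}$ is additive. Hence
\begin{align*}
[\rho|_{\partial D}]
&=\pm[a,\,b+x\circ y]\pm(b+x\circ y)\circ\nu_{20}\\
&=\pm[a,\,x\circ y]\pm x\circ y\circ\nu_{20}.
\end{align*}
The Whitehead map $A*B\to\Sigma A\vee\Sigma B$ is natural in $B$. Applying
this to $y'\colon S^{19}\to S^6$ and using Proposition~\ref{p:toda}(c), we
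get
\[
[a,\,x\circ Ey']=[a,x]\circ(1_{S^3}*y')=\pm[a,x]\circ E^3y=0.
\]
The remaining term equals $x\circ E^4\beta$ by
Proposition~\ref{p:toda}(a),(b).
\end{proof}

By Lemmas~\ref{l:M} and~\ref{l:N}, the sections $\lambda$ and $\rho$ satisfy
the hypothesis of Proposition~\ref{p:glue} with $k=3$. Therefore
$\cat(M\# N)\le3$. On the other hand, generators of $H^2(P)$, $H^{20}(P)$
and $H^2(S^2)$ have nonzero product in $H^{24}(M)$, and the product remains
nonzero in $H^{24}(M\# N)$. So $\cat(M\# N)=3$. Together with
Lemma~\ref{l:four}, this proves Theorem~\ref{th:1}.\qed

\section{Proof of Theorem~\ref{th:2}}\label{s:2}

For $n=1$ all three manifolds are circles. Let $n\ge2$, and let
$X=M_1\# M_2$ and $Y\simeq M_1\vee M_2$ be as in section~\ref{s:prelim}.

We have $\cat Y=k$, so $G^kY\to Y$ has a section. If $k\ge2$, then
$\cat X\le k$ by Proposition~\ref{p:down}. A closed manifold of category $1$
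is a homotopy sphere~\cite{CLOT}. Hence, if $k=1$, then $X$ is a connected
sum of homotopy spheres, and $\cat X=1$.

For the lower bound we may assume that $\cat M_1=k$. Let
$q\colon X\to M_1$ collapse $M_2\setminus\Int D$ to a point $z$. It is a
homeomorphism over $M_1\setminus\{z\}$. Let $U_0,\dots,U_j$ be an open cover
of $X$ by sets contractible in $X$. The sets $q(U_i)\setminus\{z\}$ are open
and cover $M_1\setminus\{z\}$. The inclusion of $q(U_i)\setminus\{z\}$ into
$M_1$ factors through $U_i\subset X$, so it is null-homotopic. Adding an
open ball about $z$, we obtain $k\le j+1$.\qed

\section{Examples}\label{s:ex}

Both published arguments for $\cat(M_1\# M_2)\ge\cat M_1$ overlook the
freedom used in Lemma~\ref{l:N}: over the collapsed summand, a section can
have an essential component in the direction of the fiber. We refer to the
arXiv versions of the two papers.

\subsection*{A lift of the collapsing map need not give a section}
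The proof of \cite[Lemma 10]{DS1} starts from a lift of
$q\colon M_1\# M_2\to M_1$ and obtains a section over the $(n-1)$-skeleton
of $M_1$, with obstruction $\kappa$. It asserts that $q^*\kappa=0$ because
$q$ has a lift, and deduces $\kappa=0$ from the injectivity of $q^*$.
However, $q^*\kappa$ is the obstruction for one particular partial lift,
which is constant on the $(n-1)$-skeleton of $M_2$. The given lift may
differ from it there.

That argument would apply to any fibration with simply connected fiber. Take
$M_1=S^4$ and $M_2=S^2\times S^2$, and turn $q\colon S^2\times S^2\to S^4$
itself into a fibration. Then $q$ has a lift. There is no section, since
every map $S^4\to S^2\times S^2$ has degree zero.

\subsection*{A section need not commute with a retraction}
In \cite[\S3.2]{DS2} a fibration with a section $s$ is retracted onto a
subfibration, by maps $r$ of the bases and $R$ of the total spaces, and $s'$
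is the restriction of $Rs$ to the smaller base. The argument there requires
$s'r$ and $Rs$ to induce the same homomorphisms of homotopy groups. Take the
trivial bundle $S^2\times S^2\to S^2$, retract it onto one fiber, and let
$s$ be the diagonal. Then $s'r$ is constant, while $Rs$ is the identity of
$S^2$.

\medskip
We do not know whether the dimension in Theorem~\ref{th:1} is close to
optimal.

\begin{problem}
What is the least dimension in which~\eqref{eq:sum} fails?
\end{problem}

\end{document}
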